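\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rk}[theo]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Ha}{\mathrm{Ha}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
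\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Non-cohomological points in ordinary families]{Non-cohomological points in ordinary families of Siegel-Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rigidity theorem for ordinary Siegel-Hilbert cusp forms of non-cohomological weight with a Steinberg component, in any genus and over any totally real field. In genus two it implies that, at a fixed level, such eigenforms exist in only finitely many of the weights $(k,2)$. The main step is a classicality theorem in singular scalar weight with nebentypus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Automorphic forms of non-cohomological weight are usually studied by deforming them $p$-adically to cohomological weights. Kisin-Lai \cite{KL} constructed such deformations for Hilbert modular forms, and Mok-Tan \cite{MT} for Siegel-Hilbert modular forms. The latter were applied in \cite{Mok} to forms of genus two and weight $(k,2)$.

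This paper concerns the opposite question. The non-cohomological weights lie on walls in weight space, such as the line of weights $(k,2)$, and a Hida family has members above every point of a wall that it meets. Can a Zariski dense set of these members be classical? For functorial lifts this does happen: the Yoshida lifts of two Hida families, taken in equal weights, are an example. One expects that it does not happen otherwise.

For elliptic modular forms this is a theorem of Ghate-Vatsal \cite{GV}: a Hida family with infinitely many classical members of weight one has complex multiplication. The Hilbert modular case was studied in \cite{BGV}. Both works use that Galois representations in parallel weight one have finite image, a tool that is missing in higher genus. The analogous expectations in Betti cohomology are due to Calegari-Mazur \cite{CM} for $\GL_2$ over fields with a complex place, and to Ash-Pollack-Stevens \cite{APS} for $\GL_3$. There the evidence consists of computed examples, results conditional on transcendence conjectures, and families built at auxiliary levels; see also \cite{Se} and \cite{Ch}.

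We prove the expected rigidity for ordinary Siegel-Hilbert forms with a Steinberg component. Let $F$ be a totally real field and $p$ an odd prime unramified in $F$.

\begin{theo}[Corollary \ref{genus2}]\label{A}
Fix a level prime to $p$. There are only finitely many integers $k\geq 2$ for which there exists a Siegel-Hilbert cusp eigenform over $F$ of genus two, of that level and of parallel weight $(k,2)$, which is ordinary at $p$ and Steinberg at some finite place.
\end{theo}

By contrast, a single ordinary form with a Steinberg component gives rise to such forms in infinitely many cohomological weights.

In genus $g$, a weight $(k_{\tau,1}\geq\dots\geq k_{\tau,g})_\tau$ with all $k_{\tau,g}\geq g$ is non-cohomological exactly when some $k_{\tau,g}$ equals $g$. For a non-empty set $S$ of primes above $p$, the \emph{wall} attached to $S$ is the part of weight space where $k_{\tau,g}=g$ for all $\tau$ above $S$.

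\begin{theo}[Corollary \ref{nondense} and Lemma \ref{stab}]\label{B}
Fix $g\geq 2$, a level prime to $p$, and a wall. The weights on this wall of the ordinary cusp eigenforms of that level with a Steinberg component are Zariski dense in no irreducible component of the wall. They have density zero among the classical weights on the wall.
\end{theo}

Theorem \ref{main} is more precise and also allows nebentypus at $p$. The proofs make no use of Galois representations, so there is no hypothesis on a residual representation.

The argument plays two primes against each other. Working $p$-adically, we move a hypothetical family along the wall to a very small scalar weight, at the cost of a nebentypus, and we prove that the resulting form is still classical (Theorem \ref{classical}). We then work $\ell$-adically at the Steinberg place, where the Fourier coefficients of this form would have unbounded denominators. The second step is the familiar reason why a newform of weight one is nowhere Steinberg.

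The closest earlier work on the first step is Pilloni's higher Hida theory \cite{Pi20}. He treats genus two over $\QQ$, without nebentypus. It was extended in \cite{BCGP} to totally real fields in which $p$ splits completely; see also \cite{MTW} for parabolic eigenvarieties in genus two. We take from \cite{Pi20} the idea of working on an Igusa tower that extends beyond the ordinary locus. Our treatment differs in that we need neither a perfect complex nor Hecke operators on the integral cohomology of this tower. We regard sections over it as a closed subspace of Hida's $p$-adic forms, and deduce their overconvergence from the case of the ordinary locus by a lemma on weak completions. This is why arbitrary genus, nebentypus and residue degrees cause no difficulty. The final passage to a classical form uses the higher Coleman theory of Boxer-Pilloni \cite{BP}.

We do not obtain the full expectation. Forms of positive slope are not treated, and the Steinberg hypothesis is essential to the method. Lifts from $\GL_2$ over a CM field are nowhere Steinberg, so the conjecture of Calegari-Mazur does not follow.

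Section 2 introduces the partial Igusa towers and rules out Steinberg forms of small weight. Section 3 compares forms on these towers with Hida's $p$-adic forms. Section 4 proves the classicality theorem, and Section 5 deduces the results on families.

\section*{Notation}

\begin{itemize}
\item $F$ is a totally real field with ring of integers $\cO$, and $g\geq 2$.
\item $p$ is an odd prime unramified in $F$. We fix an isomorphism $\bar{\QQ}_p\simeq\CC$ and normalize $v_p(p)=1$.
\item $L\subset\bar{\QQ}_p$ is a finite extension of $\QQ_p$ containing all conjugates of $F$, with integers $\cO_L$ and uniformizer $\varpi$. It is enlarged when necessary.
\item $\Sigma$ is the set of embeddings $F\to L$. For a set $S$ of primes $\fp\mid p$, we let $\Sigma_S\subset\Sigma$ consist of the embeddings inducing a prime of $S$.
\item A hat on an $\cO_L$-algebra or $\cO_L$-scheme denotes $p$-adic completion.
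\end{itemize}

\section{Siegel-Hilbert moduli spaces}

\subsection{Forms and weights}

Let $V=\cO^{2g}$, with its standard symplectic form and basis $e_1,\dots,e_{2g}$. For $i\leq g$ let $V_i$ be the span of $e_1,\dots,e_i$, so that $V_g$ is Lagrangian. Let $G\subset\mathrm{Res}_{F/\QQ}\GSp_{2g}$ be the subgroup on which the similitude $\nu$ is rational. This is the group $G'$ of \cite{MT}, and a Siegel-Hilbert form will mean a form on $G$. Let $B\subset G$ be the stabilizer of the flag $(V_i)$, $T$ the diagonal torus, and $\rho$ half the sum of the positive roots. For each $\tau\in\Sigma$ there is one long simple root $\alpha_\tau$.

Fix a neat open subgroup $K^p\subset G(\hat{\ZZ}^p)$. Let $X$ be the smooth PEL moduli scheme of level $K^p$ over $\cO_L$, and $\bar X$ a smooth projective toroidal compactification \cite{La}. It carries a semi-abelian scheme $A$ with $\cO$-action, whose sheaf of invariant differentials is a sum $\omega=\bigoplus_\tau\omega_\tau$ of bundles of rank $g$. The ordinary locus is dense in the special fibre \cite{We}. At every level, $D$ denotes the reduced boundary.

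A \emph{weight} is a tuple of integers $\kappa=(k_{\tau,1}\geq\dots\geq k_{\tau,g})_{\tau\in\Sigma}$ with all $k_{\tau,g}\geq g$. The automorphic bundle $\omega^\kappa$ is the direct image of a line bundle on the scheme of full flags in the $\omega_\tau$. Thus a choice of full flags gives an evaluation map
\begin{equation}\label{eval}
\omega^\kappa\longrightarrow\bigotimes_{\tau,i}(\mathrm{gr}_i\,\omega_\tau)^{k_{\tau,i}},
\end{equation}
where $\mathrm{gr}_1\omega_\tau$ is the quotient line. We write $S_\kappa(K_p)$ for the $L$-space of cusp forms of weight $\kappa$ and level $K^pK_p$.

A weight is \emph{scalar} if $k_{\tau,i}=r_\tau$ is independent of $i$. We then denote it by $r$, and $\omega^r=\bigotimes_\tau(\det\omega_\tau)^{r_\tau}$. A weight is \emph{$S$-singular} if $k_{\tau,g}=g$ for all $\tau\in\Sigma_S$. It is \emph{exactly $S$-singular} if moreover $k_{\tau,g}>g$ for $\tau\notin\Sigma_S$.

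\subsection{Partial Igusa towers}

Let $S$ be a set of primes above $p$, possibly empty. Put $g_\fp=g-1$ for $\fp\in S$ and $g_\fp=g$ for the other $\fp\mid p$, and set
\[V_S=\bigoplus_{\fp\mid p}V_{g_\fp}\otimes_\cO\cO_\fp .\]
For $n\geq1$, consider the functor on $\bar X$-schemes of $\cO$-linear closed immersions of group schemes
\[j:V_S\otimes_{\ZZ_p}\mu_{p^n}\longrightarrow A.\]
Since $A[p^n]$ is quasi-affine over $\bar X$, this functor is represented by a quasi-projective $\bar X$-scheme. That scheme is \'etale over $\bar X$, because homomorphisms from a group of multiplicative type to a smooth commutative group lift uniquely along nilpotent thickenings \cite[IX, 3.6]{SGA}.

The upper unipotent subgroup of $\prod_\fp\GL_{g_\fp}(\cO_\fp/p^n)$ acts freely on it. Let $X_{S,n}$ be the union of the connected components of the quotient that meet the special fibre. We write $\Ig_n=X_{\emptyset,n}$.

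Let $K_{S,n}\subset G(\ZZ_p)$ consist of the $\gamma$ which, modulo $p^n$, preserve $V_i\otimes\cO_\fp$ for all $\fp$ and all $i\leq g_\fp$, and act on the successive quotients by $\nu(\gamma)$. It contains $K_n:=K_{\emptyset,n}$. Let $\bar X_{S,n}$ be the normalization of $\bar X$ in the Shimura variety of level $K^pK_{S,n}$. Its generic fibre is a toroidal compactification of that variety.

\begin{lemma}\label{tower}
(1) On special fibres, $X_{S,m}\to X_{S,n}$ is \'etale and surjective for $m\geq n$, the map $\Ig_n\to X_{S,n}$ is \'etale with dense image, and $\Ig_n$ is finite \'etale over the ordinary locus.

(2) $X_{S,n}$ is smooth over $\cO_L$ and is a dense open subscheme of $\bar X_{S,n}$.
\end{lemma}

\begin{proof}
At a geometric point $x$ of the special fibre of $\bar X$, the multiplicative part of $A_x[p^\infty]$ is $P\otimes\mu_{p^\infty}$. Here $P=\bigoplus P_\fp$ with $P_\fp$ free over $\cO_\fp$ of rank at most $g$, and all ranks equal $g$ exactly when $x$ is ordinary. The maps $j$ above $x$ are the $\cO$-linear injections $V_S/p^n\to P/p^n$. These are split, so they lift modulo $p^m$, and they can be completed to bases when $x$ is ordinary. As the ordinary locus is dense in any \'etale scheme over the special fibre, (1) follows.

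At a point of characteristic $p$ away from the boundary, the image of $j$ is isotropic over the complete local ring, since a connected group has no non-zero map to an \'etale one. Hence, over $X_L$, the scheme $X_{S,n}$ is a union of components of the cover of level $K_{S,n}$. This cover is connected above each component of $X_L$, because $\nu(K_{S,n})=\ZZ_p^\times$. So all its components occur, and Zariski's main theorem gives (2).
\end{proof}

\subsection{Steinberg forms of small weight}

Let $v$ be a prime of $F$ above $\ell\neq p$, and $I_v\subset\Sp_{2g}(F_v)$ the Iwahori subgroup attached to $B$. Put
\[t_a=\begin{pmatrix}a1_g&\\&a^{-1}1_g\end{pmatrix},\qquad u(b)=\begin{pmatrix}1_g&b\\&1_g\end{pmatrix}.\]
Let $T_v$ be the operator $[I_vt_aI_v]$ on $I_v$-invariant forms, where $a$ is a uniformizer of $F_v$. For any $a\in\cO_v$ of valuation $m$ we have
\begin{equation}\label{Tv}
T_v^m=\sum_{b\in\Sym_g(\cO_v)/a^2}u(b)t_a,
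\end{equation}
where $\Sym_g$ denotes symmetric matrices.

A form is \emph{Steinberg at $v$} if it generates a multiple of the Steinberg representation of $\Sp_{2g}(F_v)$. On the $I_v$-invariants of that representation the Iwahori-Hecke algebra acts by the sign character. The element defining $T_v$ has even length $g(g+1)$. So an $I_v$-invariant form $f$ which is Steinberg at $v$ satisfies $T_vf=f$.

\begin{defn}
A scalar weight $r$ is \emph{$v$-small} if there is a valuation $w$ of $\bar\QQ$ above $\ell$ such that
\[\sum_{\tau:\ w\circ\tau\text{ induces }v}(r_\tau-g-1)<0.\]
\end{defn}

For any given $\tau$ we can choose $w$ so that $w\circ\tau$ induces $v$. Hence $r$ is $v$-small if all $r_\tau\leq g+1$ and some $r_\tau=g$.

\begin{prop}\label{small}
Let $f$ be an $I_v$-invariant classical form of any level and of $v$-small scalar weight $r$. If $T_vf=f$, then $f=0$.
\end{prop}

\begin{proof}
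View $f$ as a function $f(z,h)$, with $z$ in a product of Siegel upper half spaces and $h\in G(\mathbf A_f)$. Let $K\supset I_v$ be its level, and suppose $f\neq0$. By weak approximation there is an $h$ with $h_\ell=1$ such that $\varphi=f(\cdot,h)$ is non-zero.

Choose an ideal $\mathfrak n$ prime to $v$ such that $hKh^{-1}$ contains the principal congruence subgroup of level $\mathfrak n$ of $\Sp_{2g}$ away from $v$. Choose a generator $a\equiv1\pmod{\mathfrak n}$ of a positive power of $v$. In (\ref{Tv}) we may let $b$ run over $\Sym_g(\mathfrak n)/a^2$. The elements $u(b)t_a\in\Sp_{2g}(F)$ then lie in $hKh^{-1}$ away from $v$, so that
\[\varphi(z)=\prod_\tau\tau(a)^{-gr_\tau}\sum_b\varphi\bigl(a^{-2}(z-b)\bigr).\]
The sum has $N_{F/\QQ}(a)^{g(g+1)}$ terms. The Fourier coefficients $c(\xi)$ of $\varphi$, indexed by the lattice dual to $\Sym_g(\mathfrak n)$, therefore satisfy
\[c(a^2\xi)=\beta\,c(\xi),\qquad\beta=\prod_\tau\tau(a)^{g(r_\tau-g-1)}.\]
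The number $w(\tau(a))$ has one and the same positive value for all $\tau$ such that $w\circ\tau$ induces $v$, and is zero for the other $\tau$. Hence $w(\beta)<0$.

On the other hand, $f$ is a linear combination of forms defined over a number field. Their Fourier expansions are their values on the Mumford family, and so have bounded denominators (\cite[Ch.~V]{FC}, \cite[Ch.~7]{La}). Take $\xi$ with $c(\xi)\neq0$, and apply a $\bar\QQ$-linear map $\CC\to\bar\QQ$ sending $c(\xi)$ to $1$. We find that the powers of $\beta$ have bounded denominators, a contradiction.
\end{proof}

\section{$p$-adic Siegel-Hilbert modular forms}

\subsection{Preliminaries from Hida theory}

Hida's module of $p$-adic cusp forms is
\[\cV=\varprojlim_s\varinjlim_nH^0\bigl(\Ig_n\otimes\cO_L/p^s,\cO_{\Ig_n}(-D)\bigr).\]
The group $T_0=((\cO\otimes\ZZ_p)^\times)^g$ acts on it, and we put $\Lambda=\cO_L[[T_0]]$. We identify a weight $\kappa$ with the character $x\mapsto\prod\tau(x_i)^{k_{\tau,i}}$ of $T_0$.

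Modulo $p^n$, the point $j$ of $\Ig_n$ gives full flags in the $\omega_\tau$ with trivialized graded pieces. So (\ref{eval}) defines a map
\[S_\kappa(K_n)\longrightarrow\cV[1/p].\]
This map is injective. Indeed, the flags coming from the lifts of a given level structure are Zariski dense in the flag variety, and the generic fibre of $\widehat{\Ig}_n$ meets every component of the Shimura variety. We treat the map as an inclusion. A form with nebentypus $\chi$ then has weight $\kappa\chi$, meaning that $T_0$ acts on it through this character.

The group $\Sp_{2g}(F_v)$ acts by prime-to-$p$ quasi-isogenies, and hence acts isometrically on the union of the spaces $\cV$ over all tame levels. The inclusions above commute with this action in every weight.

Let $T^+$ be the monoid of $t\in T(\QQ_p)$ whose entries at each $\fp$ are powers of $p$, and with $v_p(\alpha(t))\geq0$ for all positive roots $\alpha$. Let $\lambda$ be the dominant infinitesimal character attached to $\kappa$. Its coordinates on the derived group are $k_{\tau,i}-i$, so that
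\begin{equation}\label{wall}
\langle\lambda,\alpha_\tau^\vee\rangle=k_{\tau,g}-g.
\end{equation}
The normalized Hecke operators at $p$ are
\[U_t=p^{v_p((\lambda-\rho)(t))}[K_ntK_n],\qquad t\in T^+.\]
Fix $t_0\in T^+$ with $v_p(\alpha(t_0))>0$ for all positive roots $\alpha$, and put $U=U_{t_0}$. We use the following part of Hida's theory \cite{Hi}; see also \cite{Pi12}.

\begin{theo}[Hida]\label{hida}
(1) The $U_t$ are induced by commuting $\Lambda$-linear endomorphisms of $\cV$, and the idempotent $e=\lim U^{m!}$ exists on $\cV$.

(2) The $\Lambda$-module $\Hom_{\cO_L}(e\cV,\cO_L)$ is finitely generated.

(3) Let $r$ be a scalar weight and $\chi$ a character of $T_0$ of conductor dividing $p^n$, with $n\geq1$. Every element of $e\cV$ of weight $r\chi$ is a section of $\omega^r(-D)$ over $\widehat{\Ig}_n$.
\end{theo}

Part (3) is the usual contraction property. Modulo $p^s$ such a form is a section of $\omega^r(-D)$ with nebentypus $\chi$ over some $\Ig_m$, and $U$ lowers $m$ as long as $m>n$.

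We put
\[S_\kappa^{\rm ord}(K_{S,n})=S_\kappa(K_{S,n})\cap eS_\kappa(K_n).\]

\subsection{Forms on the partial Igusa tower}

Let $\cL=\bigotimes_{\tau\in\Sigma_S}(\det\omega_\tau)^g$, and define
\[\cV_S=\varprojlim_s\varinjlim_nH^0\bigl(X_{S,n}\otimes\cO_L/p^s,\cL(-D)\bigr).\]
Since $\cL$ is trivialized modulo $p^n$ on $\Ig_n$, pull-back gives a map $\cV_S\to\cV$.

\begin{prop}\label{VS}
(1) This map identifies $\cV_S$ with a closed submodule of $\cV$ with torsion-free quotient.

(2) If $\kappa$ is $S$-singular, then $S_\kappa(K_{S,n})\subset\cV_S[1/p]$.

(3) Let $r$ be an $S$-singular scalar weight, and let $\chi$ have conductor dividing $p^n$. Every $f\in\cV_S\cap e\cV$ of weight $r\chi$ is a section of $\omega^r(-D)$ over $\hat X_{S,n}$.
\end{prop}

\begin{proof}
(1) By Lemma \ref{tower}, the map $\Ig_n\to X_{S,n}$ is flat and has schematically dense image modulo every power of $\varpi$. So pull-back is injective modulo every power of $\varpi$, which gives all the assertions.

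(2) On $X_{S,m}\otimes\cO_L/p^m$, the map $j$ gives quotients of $\omega_\tau$ of ranks $1,\dots,g-1$ at least, and hence a full flag. All graded pieces are trivialized, except the last one when $\tau\in\Sigma_S$. That piece is identified with $\det\omega_\tau$, and it occurs in (\ref{eval}) with exponent $g$. So the target of (\ref{eval}) is $\cL$.

A form in $S_\kappa(K_{S,n})$ becomes, after multiplication by a power of $p$, a section over $X_{S,n}$. Applying (\ref{eval}) for all $m\geq n$ gives the required element of $\cV_S$.

(3) Work modulo $p^s$. For large $m$ we have $\cL=\omega^r$ on $X_{S,m}$, and $f$ is a section of $\omega^r(-D)$ there. By \'etale descent it suffices to show that its two pull-backs to $X_{S,m}\times_{X_{S,n}}X_{S,m}$ agree.

They agree on $\Ig_m\times_{\Ig_n}\Ig_m$, by Theorem \ref{hida}(3). This scheme is \'etale over the previous one and covers its ordinary locus, because two partial bases that are congruent modulo $p^n$ can be completed by the same vectors. The ordinary locus is schematically dense, so the pull-backs agree.
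\end{proof}

\subsection{Forms of level prime to $p$}

A form $f\in S_\kappa(G(\ZZ_p))$ which is an eigenvector for the spherical Hecke algebra at $p$ is called \emph{ordinary} if $ef\neq0$.

\begin{lemma}\label{stab}
If $f$ is ordinary and $\kappa$ is $S$-singular, then $ef\in S_\kappa^{\rm ord}(K_{S,1})$.
\end{lemma}

\begin{proof}
Let $M\supset T$ be the Levi subgroup over $\QQ_p$ with simple roots $\alpha_\tau$, $\tau\in\Sigma_S$. Let $\Pi$ be the representation of $G(\QQ_p)$ generated by $f$, and $I$ the Iwahori subgroup. Let $e_M$ be the projector onto the part of $\Pi^I$ where $U_t$ has unit eigenvalues for every $t\in T^+$ central in $M$. These operators preserve invariance under the parahoric subgroup of type $M$, which contains $K_{S,1}$. So it suffices to show that $e_M=e$ on $\Pi^I$.

The eigenvalues of the operators $[ItI]$ on $\Pi^I$ are the $\delta_B^{-1/2}(t)\theta(t)$, where $\theta$ runs over the unramified characters in the normalized Jacquet module \cite{Ca}. These characters lie in one orbit of the relative Weyl group. Regard $s(\theta)=-v_p\circ\theta$ as a rational character of the maximal split subtorus of $T_{\QQ_p}$, and let $\bar\lambda$ be the restriction of $\lambda$ to that torus. Then $\theta$ contributes to $e\Pi^I$ exactly when $s(\theta)=\bar\lambda$.

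Some $\theta$ does contribute, so every $s(\theta)$ has the same length as $\bar\lambda$ for an invariant scalar product. If $\theta$ contributes to $e_M\Pi^I$, then $s(\theta)-\bar\lambda$ is a linear combination of roots of $M$. These roots are orthogonal to $\bar\lambda$ by (\ref{wall}). Equality of lengths now forces $s(\theta)=\bar\lambda$.
\end{proof}

\section{Overconvergence and classicality}

Let $\bar\cX_{S,n}$ be the adic space attached to the generic fibre of $\bar X_{S,n}$. Let $\cX_{S,n}$ be the generic fibre of $\hat X_{S,n}$, a quasi-compact open subset of it. A section of a vector bundle over $\cX_{S,n}$ is \emph{overconvergent} if it extends to a neighbourhood of the closure of $\cX_{S,n}$.

This condition is local on the special fibre of $X_{S,n}$. Over an affine open $\Spec R$ on which the bundle is trivial, the germs of such extensions are the sections with coordinates in $R^\dagger[1/p]$, where $R^\dagger\subset\hat R$ is the weak completion \cite[\S2]{Be}. In particular, a germ is determined by its restriction to $\cX_{S,n}$, and even by its pull-back to $\cX_{\emptyset,n}$.

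Throughout this section $r$ is a scalar weight and $\chi$ has conductor dividing $p^n$.

\subsection{Overconvergence on the ordinary locus}

The next statement is standard, and we recall the argument.

\begin{lemma}\label{ordoc}
Every $f\in e\cV$ of weight $r\chi$ is an overconvergent section of $\omega^r(-D)$ over $\cX_{\emptyset,n}$.
\end{lemma}

\begin{proof}
Let $\mathcal B$ be the Banach space of sections over $\cX_{\emptyset,n}$. It contains $f$ by Theorem \ref{hida}(3). Let $\Ha$ be a lift of a power of the Hasse invariant to the minimal compactification of $X$, where its non-vanishing locus is affine.

The scheme $\bar X_{\emptyset,n}[1/\Ha]$ is proper over this affine scheme, and $\widehat{\Ig}_n$ is open and closed in its completion by Lemma \ref{tower}. By the theorem on formal functions, sections defined wherever $\Ha\neq0$ are dense in $\mathcal B$. So overconvergent sections are dense.

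Let $U_{(p)}=U_t$ for $t=\mathrm{diag}(p1_g,1_g)$. On overconvergent sections this operator improves the radius of overconvergence and is completely continuous \cite[\S4.2]{MT}. The part of slope $\leq0$ is therefore finite dimensional and independent of the radius, and $U_{(p)}^m\to0$ on its complement. Let $\mathcal B_0\subset\mathcal B$ be the image of that part.

For overconvergent $h$, the distance from $U_{(p)}^mh$ to $\mathcal B_0$ tends to zero. Since $U_{(p)}$ has norm at most one on $\mathcal B$, the same holds for all $h\in\mathcal B$. Finally $U_{(p)}^{m!}f\to f$, because $f$ lies in a finite dimensional space on which $U_{(p)}$ has unit eigenvalues. Hence $f\in\mathcal B_0$.
\end{proof}

\subsection{Overconvergence on the partial Igusa tower}

\begin{lemma}\label{dagger}
Let $R\to R'$ be an \'etale map of smooth $\cO_L$-algebras, with $R/\varpi$ a domain and $R'/\varpi\neq0$. Then $\hat R\cap R'^\dagger=R^\dagger$ inside $\hat R'$.
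\end{lemma}

\begin{proof}
By Noether normalization there is a map $P=\cO_L[x_1,\dots,x_N]\to R$ which is finite and injective modulo $\varpi$. It is flat modulo $\varpi$, since $R/\varpi$ is regular. Choose $h\in P$, non-zero modulo $\varpi$, such that $R'[1/h]$ is finite over $P[1/h]$ modulo $\varpi$. Only the reduction of $h$ matters, so after a change of variables we may take $h$ monic in $x_N$.

A map of flat weakly complete finitely generated algebras which is finite and flat modulo $\varpi$ is finite and flat \cite{MW}. Thus $R[1/h]^\dagger$ is a direct summand of the finite module $R'[1/h]^\dagger$, and this decomposition passes to completions. An element of $\hat R\cap R'^\dagger$ therefore lies in $R[1/h]^\dagger$.

Likewise $R^\dagger$ is finite projective over $P^\dagger$. The rings $\hat R$, $R[1/h]^\dagger$ and $\widehat{R[1/h]}$ are obtained from it by base change to the corresponding rings for $P$. It remains to show that
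\[\hat P\cap P[1/h]^\dagger=P^\dagger .\]

Let $q:P[1/h]\to P$ send $a/h^m$ to the quotient in the Euclidean division of $a$ by $h^m$ with respect to $x_N$. This is a well defined $\cO_L$-linear map which is the identity on $P$. Give $x_1,\dots,x_{N-1}$ degree one, and give $x_N$ a degree so large that the leading term of $h$ is its top power of $x_N$. Then $\deg q(a/h^m)\leq\deg a$. Hence the continuous extension of $q$ to the completions maps $P[1/h]^\dagger$ into $P^\dagger$. It is the identity on $\hat P$, which proves the claim.
\end{proof}

\begin{prop}\label{oc}
If $r$ is $S$-singular, every $f\in\cV_S\cap e\cV$ of weight $r\chi$ is an overconvergent section of $\omega^r(-D)$ over $\cX_{S,n}$.
\end{prop}

\begin{proof}
By Proposition \ref{VS}(3), $f$ is a section over $\hat X_{S,n}$. Its pull-back to $\widehat{\Ig}_n$ is overconvergent by Lemma \ref{ordoc}. Apply Lemma \ref{dagger} to affine opens of $X_{S,n}$ and of $\Ig_n$, which is possible by Lemma \ref{tower}(1).
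\end{proof}

\subsection{Analytic continuation}

Let $\Fl$ be the adic space over $L$ of $\cO$-stable Lagrangian subspaces of $V\otimes_{\ZZ}L$, with the right action $y\cdot\gamma=\gamma^{-1}y$. It is a product of Lagrangian Grassmannians indexed by $\Sigma$. Let $y_0\in\Fl$ be the point $V_g$. There is one Schubert curve $C_\tau$ for each $\tau$: it consists of the Lagrangians that contain $V_{g-1}$ in the factor $\tau$ and equal $V_g$ in the other factors.

Let $\Fl_S\subset\Fl$ be the locus of Lagrangians containing $V_S$. It is the product of the $C_\tau$ with $\tau\in\Sigma_S$. For any of these subvarieties $Y$, we write $]Y[$ for the open tube of its reduction.

We use the Hodge-Tate period map $\pi$ of \cite{Sc}, extended to toroidal compactifications as in \cite{PS} and \cite{BP}. It is $G(\QQ_p)$-equivariant. It sends an abelian variety $A$ with trivialized Tate module, over a complete algebraically closed field $C$, to $\Lie A(1)\subset T_pA\otimes C$.

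A $K$-stable open $W\subset\Fl$ defines an open subset $\pi^{-1}(W)$ at level $K$. Sections of $\omega^r$ or $\omega^r(-D)$ over it do not depend on the cone decomposition. If $WtK\subset W'$, then $[KtK]$ maps sections over $\pi^{-1}(W')$ to sections over $\pi^{-1}(W)$.

For rational $a>0$, let $W_a$ be the quasi-compact open set of points congruent modulo $p^a$ to a point of $\Fl_S$. Put
\[\cW_a=\pi^{-1}(W_aK_{S,n})\subset\bar\cX_{S,n}.\]

\begin{lemma}\label{nbhd}
The $\cW_a$ form a fundamental system of neighbourhoods of the closure of $\cX_{S,n}$.
\end{lemma}

\begin{proof}
The $\cW_a$ are quasi-compact and open, with intersection $\mathcal Z=\pi^{-1}(\Fl_SK_{S,n})$. By compactness of the constructible topology, every open set containing $\mathcal Z$ contains some $\cW_a$. Both $\mathcal Z$ and the closure of $\cX_{S,n}$ are closed and stable under generization. So it suffices to show that $\mathcal Z$ and $\cX_{S,n}$ have the same points of rank one.

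Such a point gives a semi-abelian scheme over $\cO_C$. Let $H$ be the $p$-divisible group of its Raynaud extension. The period is the subspace $\Lie H\otimes C(1)$ of $T_pH\otimes C$, where $T_pH$ is a saturated submodule of $V\otimes\ZZ_p$. This description also holds at the boundary (\cite[III.3]{Sc}, \cite{PS}).

By the classification of $p$-divisible groups over $\cO_C$ \cite[Theorem B]{SW}, the vectors of $T_pH$ lying in this subspace form the Tate module of the multiplicative part of $H$. Hence the point lies in $\mathcal Z$ exactly when its level structure comes from a closed immersion $V_S\otimes\mu_{p^\infty}\to H$. As in Lemma \ref{tower}, this holds exactly when the level structure extends to a closed immersion $V_S\otimes\mu_{p^n}\to H$ over $\cO_C$. That is the condition for the point to lie in $\cX_{S,n}$.
\end{proof}

Let $Q$ be the stabilizer of $V_S$ in $G_{\QQ_p}$, with unipotent radical $N_Q$ and opposite unipotent radical $\bar N_Q$. Let $t_S\in T^+$ act by $p^2$ on $V_S$, by $p$ on $V_S^\perp/V_S$, and by $1$ on the remaining quotient. Put $U_S=U_{t_S}$. For both $K=K_n$ and $K=K_{S,n}$, the Iwahori factorization gives
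\begin{equation}\label{cosets}
Kt_SK=\coprod_{u\in N_Q(\ZZ_p)/t_SN_Q(\ZZ_p)t_S^{-1}}u\,t_SK.
\end{equation}
In particular $U_S$ preserves $S_\kappa^{\rm ord}(K_{S,n})$.

\begin{prop}\label{cont}
Let $f$ be as in Proposition \ref{oc}, and suppose that $f$ is an eigenvector of $U_S$. Then $f$ extends to a section of $\omega^r(-D)$ over $\pi^{-1}(]\Fl_S[)$.
\end{prop}

\begin{proof}
The variety $\Fl_S$ is a $Q$-orbit. Hence $W_a$ is stable under $Q(\ZZ_p)$ and equals $\Fl_S\cdot\bar N_{Q,a}$, where $\bar N_{Q,a}$ is the subgroup of $\bar N_Q$ of elements congruent to $1$ modulo $p^a$. We have $t_S^{-1}\bar N_{Q,a}t_S\subset\bar N_{Q,a+1}$. By (\ref{cosets}), $U_S$ therefore maps sections over $\cW_{a+1}$ to sections over $\cW_a$.

By Proposition \ref{oc} and Lemma \ref{nbhd}, $f$ extends to $\cW_a$ for large $a$. Its eigenvalue $\alpha$ is a unit, since $f\in e\cV$. The identity $U_Sf=\alpha f$ holds on the Igusa tower, hence for germs, hence on $\cW_a$ for large $a$.

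For any $a>0$, the section $\alpha^{-m}U_S^mf$ over $\cW_a$ is thus defined and independent of $m$ for large $m$. These sections glue, and the union of the $\cW_a$ is $\pi^{-1}(]\Fl_S[)$.
\end{proof}

\subsection{Classicality}

We now work at level $K_n$. Put $H^0_{\rm oc}=H^0(\pi^{-1}(]y_0[),\omega^r)$. Let $H^1_\tau$ be the first cohomology group of $\omega^r$ on $\pi^{-1}(]C_\tau[)$ with support in the complement of $\pi^{-1}(]y_0[)$. There is a connecting map
\[d_\tau:H^0_{\rm oc}\longrightarrow H^1_\tau,\]
which kills the sections that extend to $\pi^{-1}(]C_\tau[)$.

Boxer and Pilloni construct the finite slope parts of these groups. A superscript $\leq0$ denotes the finite dimensional part where $U$ has slope at most zero. On the complement of $(H^0_{\rm oc})^{\leq0}$ we have $U^m\to0$.

\begin{theo}[Boxer-Pilloni]\label{BP}
(1) An element of $(H^0_{\rm oc})^{\leq0}$ whose image in $(H^1_\tau)^{\leq0}$ vanishes for every $\tau$ is the restriction of a classical form.

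(2) If $r_\tau>g$, every cuspidal element of $(H^0_{\rm oc})^{\leq0}$ has zero image in $(H^1_\tau)^{\leq0}$.
\end{theo}

We indicate how these statements are read off from \cite{BP}, where Theorems 1.2.1 and 1.3.1 summarize results proved with nebentypus in \S\S5--6. The finite slope groups $H^i_w$, indexed by Schubert cells, form a spectral sequence converging to classical cohomology, and $H^i_w=0$ when $i$ is less than the length of $w$. So the classical finite slope forms are the kernel of the first differential out of $H^0_1$. The components of that differential are the $d_\tau$, which gives (1).

A cuspidal element maps to the interior part of $H^1_\tau$. In our normalization, the slope bound for interior cohomology says that all slopes of $U$ there are at least
\[\langle\lambda,\alpha_\tau^\vee\rangle\,v_p(\alpha_\tau(t_0))=(r_\tau-g)\,v_p(\alpha_\tau(t_0)).\]
This gives (2). The bound says nothing when $r_\tau=g$, and the partial Igusa tower supplies the missing information in that case.

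\begin{theo}\label{classical}
Let $r$ be an exactly $S$-singular scalar weight and $\chi$ a character of finite order. Every $U_S$-eigenvector $f\in\cV_S\cap e\cV$ of weight $r\chi$ is a classical form of weight $r$.
\end{theo}

\begin{proof}
By Proposition \ref{cont}, $f$ defines a cuspidal element $\tilde f\in H^0_{\rm oc}$ which extends to $\pi^{-1}(]C_\tau[)$ for each $\tau\in\Sigma_S$. So $d_\tau\tilde f=0$ for these $\tau$.

Let $f_0$ be the component of $\tilde f$ of slope $\leq0$, which is again cuspidal. Its image in $(H^1_\tau)^{\leq0}$ vanishes for $\tau\in\Sigma_S$, because $d_\tau$ commutes with $U$. It vanishes for the other $\tau$ by Theorem \ref{BP}(2). Hence $f_0$ is classical.

It remains to compare $f$ and $f_0$ in $\cV[1/p]$. There we have $U^m(f-f_0)\to0$, so $f=ef=ef_0$. Since $U$ has no negative slopes on $\cV[1/p]$, we also have $ef_0=f_0$.
\end{proof}

\section{Families along a wall}

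\subsection{The rigidity theorem}

Let $S$ be non-empty, let $v\nmid p$, and suppose that $I_v\subset K^p$. Let $\Xi$ be the set of characters $\kappa\chi$ of $T_0$, with $\kappa$ an $S$-singular weight, such that some $S_\kappa^{\rm ord}(K_{S,n})\otimes_L\bar\QQ_p$ contains a non-zero form with nebentypus $\chi$ which is Steinberg at $v$. Let $Z$ be the Zariski closure of $\Xi$ in $\Spec\Lambda[1/p]$.

\begin{theo}\label{main}
Let $r$ be a scalar weight which is exactly $S$-singular and $v$-small. Then $Z$ contains no character $r\chi$ with $\chi$ of finite order.
\end{theo}

\begin{proof}
Take the closure in $\cV[1/p]$ of the span of all forms that are Steinberg at $v$ and lie in some $S^{\rm ord}_\kappa(K_{S,n})$, with $\kappa$ an $S$-singular weight. Let $\cC$ be its intersection with $\cV$. The module $\cC$ is stable under $T_0$ and $U_S$. It is contained in $\cV_S\cap e\cV$, by Proposition \ref{VS}(1) and (2). Every $f\in\cC$ satisfies $T_vf=f$, by continuity.

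Since $\cC$ is closed in $e\cV$ with torsion-free quotient, its dual $\cC^*=\Hom_{\cO_L}(\cC,\cO_L)$ is a quotient of the dual of $e\cV$. So $\cC^*$ is finitely generated over $\Lambda$, by Theorem \ref{hida}(2). Moreover $\cC$ is the continuous dual of $\cC^*$.

Let $\xi$ be a character of $T_0$, and enlarge $L$ to contain its values. The weight $\xi$ subspace of $\cC[1/p]$ is then dual to the fibre of $\cC^*$ at $\xi$. It is finite dimensional, and it is non-zero exactly when $\xi$ lies in the support of $\cC^*$. This support is closed and contains $\Xi$, so it contains $Z$.

Suppose that $r\chi\in Z$. Then $\cC$ contains a non-zero form $f$ of weight $r\chi$, which we may take to be an eigenvector of $U_S$. By Theorem \ref{classical}, $f$ is classical. It satisfies $T_vf=f$, so $f=0$ by Proposition \ref{small}. This is a contradiction.
\end{proof}

The \emph{wall} attached to $S$ is the closed subset of $\Spec\Lambda[1/p]$ of characters whose restriction to the $g$-th copy of $\cO_\fp^\times$ is $N_{F_\fp/\QQ_p}^g$ for every $\fp\in S$. It contains $Z$.

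\begin{coro}\label{nondense}
The set $Z$ contains no irreducible component of the wall. The $S$-singular weights that belong to $\Xi$ have density zero among all $S$-singular weights, ordered by their largest entry.
\end{coro}

\begin{proof}
Put $r_\tau=g$ for $\tau\in\Sigma_S$ and $r_\tau=g+1$ otherwise. This weight is exactly $S$-singular and $v$-small. Every component of the wall contains a character $r\chi$ with $\chi$ of finite order, so Theorem \ref{main} gives the first assertion.

Let $q$ be the order of the residue field of $L$. Write an $S$-singular weight as $r+\mu$, where $\mu\in\ZZ^N$ records the $N=g[F:\QQ]-|\Sigma_S|$ free coordinates. As a character of $T_0$, write $\mu=[\mu]\langle\mu\rangle$, with $[\mu]$ its Teichm\"uller part. The character $[\mu]$ depends only on $\mu$ modulo $q-1$, and $\langle\mu\rangle$ takes values in $1+p\cO_L$.

Fix a class modulo $q-1$, and let $\chi=[\mu]$ on this class. By Theorem \ref{main} there is a measure $\phi\in\Lambda$ which vanishes on $Z$ and not at $r\chi$. On the chosen class,
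\begin{equation}\label{series}
\phi(r+\mu)=\int_{T_0}r\chi\langle\mu\rangle\,d\phi .
\end{equation}
The right side is a power series in $\mu$ converging on the closed unit polydisc, and it is non-zero at $\mu=0$. Its zeros in $\ZZ_p^N$ form a closed set of measure zero. This proves the second assertion.
\end{proof}

\begin{coro}\label{line}
Let $r$ be as in Theorem \ref{main}. Let $\mu=(\mu_{\tau,1}\geq\dots\geq\mu_{\tau,g}\geq0)_\tau$ be a tuple of integers with $\mu_{\tau,g}=0$ for $\tau\in\Sigma_S$. Then $r+m\mu\in\Xi$ for only finitely many integers $m\geq0$.
\end{coro}

\begin{proof}
Otherwise infinitely many such $m$ lie in one class modulo $q-1$. Let $\chi=[m\mu]$ for $m$ in this class, and choose $\phi\in\Lambda$ vanishing on $Z$ and not at $r\chi$. As in (\ref{series}), the function $m\mapsto\int r\chi\langle\mu\rangle^m\,d\phi$ is a power series converging on the closed unit disc. It is non-zero at $m=0$ and has infinitely many zeros, which contradicts Strassmann's theorem.
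\end{proof}

\begin{rk}\label{level}
The assumption $I_v\subset K^p$ loses nothing. The space of all cusp forms of weight $\kappa$ that are Steinberg at $v$ has the form $\St\otimes\mathcal M$. Here $\St$ is the Steinberg representation of $\GSp_{2g}(F_v)$, and $\Sp_{2g}(F_v)$ acts trivially on $\mathcal M$.

Given any tame level $K^p$, choose an open subgroup $K'\subset K^p$ that normalizes $I_v$ and acts trivially on the finite dimensional spaces $\St^{K^p\cap\Sp_{2g}(F_v)}$ and $\St^{I_v}$. We may also arrange that $K'I_v$ is a neat subgroup of $G(\hat\ZZ^p)$. This choice does not depend on $\kappa$. An ordinary Steinberg form of tame level $K^p$ then gives one of tame level $K'I_v$, with the same weight and the same level at $p$.
\end{rk}

\begin{coro}\label{genus2}
Fix a level prime to $p$ and an integer $i$ with $1\leq i\leq g-1$. There are only finitely many $k\geq g$ for which there exists an ordinary cusp eigenform of that level and of parallel weight
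\[(\underbrace{k,\dots,k}_{i},g,\dots,g)\]
which is Steinberg at some finite place.
\end{coro}

\begin{proof}
The Steinberg place divides the level, so we may fix it. Let $S$ be the set of all primes above $p$, and let $r$ be the parallel scalar weight $g$. By Remark \ref{level} and Lemma \ref{stab}, the weights in question lie in $\Xi$ for a suitable $K^p$. Now apply Corollary \ref{line}.
\end{proof}

Theorem \ref{A} is the case $g=2$. Theorem \ref{B} follows from Corollary \ref{nondense} by the same reductions.

For $F=\QQ$ and $g=2$ the wall has dimension one, so Corollary \ref{nondense} says that $\Xi$ itself is finite. In that case finiteness holds as $k$, the level $K_{S,n}$ and the nebentypus all vary.

\subsection{Complement}

The Steinberg condition was needed only for the final contradiction in the proof of Theorem \ref{main}. Without it, the argument still constrains every ordinary family. Let $\mathbf T$ be the $\Lambda$-algebra of endomorphisms of $e\cV$ generated by $U_S$ and the spherical Hecke operators away from $p$ and the level. It is finite over $\Lambda$.

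\begin{theo}
Let $Y\subset\Spec\mathbf T[1/p]$ be the Zariski closure of a set of systems of eigenvalues occurring in spaces $S_\kappa^{\rm ord}(K_{S,n})$ with $\kappa$ an $S$-singular weight. Let $r$ be an exactly $S$-singular scalar weight and $\chi$ a character of finite order. Then every point of $Y$ of weight $r\chi$ comes from a classical eigenform.
\end{theo}

\begin{proof}
Define $\cC$ as in the proof of Theorem \ref{main}, omitting the condition at $v$. It is stable under $\mathbf T$, and $\cC^*$ is a finitely generated $\mathbf T$-module whose support contains $Y$. A point of $Y$ therefore gives an eigenvector in $\cC\subset\cV_S\cap e\cV$, to which Theorem \ref{classical} applies.
\end{proof}

For example, take $F=\QQ$ and $g=2$. Infinitely many ordinary eigenforms of weights $(k,2)$, at a fixed level prime to $p$, force the existence of ordinary eigenforms of weight $(2,2)$ with nebentypus of arbitrarily large conductor. Removing the Steinberg hypothesis from Theorem \ref{A}, apart from lifts, is thus reduced to a question about forms of weight $(2,2)$.

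\end{document}
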